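\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remk}[thm]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\sO}{\mathcal{O}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title[Diagonal forms and Lang's exponent]{Diagonal forms over Laurent series fields in several variables and Lang's exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For an algebraically closed field $k$ of characteristic $0$ and arbitrary $n$ and $d$, we prove that every diagonal form of degree $d$ in at least $61\, n!\, d^n$ variables over $k((t_1, \ldots, t_n))$ has a nontrivial zero. Up to a factor independent of $d$, this is the bound predicted by the $C_n$ property, and the exponent $n$ cannot be lowered. In particular, the field is $C_i$ for diagonal forms for some finite $i$.

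The same bound holds for function fields over excellent henselian local domains with residue field $k$, where $n$ is the sum of the dimension and the transcendence degree.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation and the results}

A field is $C_n$ if every form of degree $d$ in more than $d^n$ variables over it has a nontrivial zero. Let $k$ be algebraically closed. The field $k(t_1, \ldots, t_n)$ is $C_n$ by the theorem of Tsen and S. Lang \cite{Lang}, and so is the iterated Laurent series field $k((t_1)) \cdots ((t_n))$ by M. Greenberg \cite{Greenberg}. It is an old problem whether the same is true of
$$
k((t_1, \ldots, t_n)) := \Frac k[[t_1, \ldots, t_n]],
$$
which lies between the two. For $n \geq 2$ this field has infinite transcendence degree over $k$, and $k[[t_1, \ldots, t_n]]$ is not a valuation ring, so neither proof applies.

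The natural first case is that of the diagonal forms
\begin{equation}\label{eqn:form}
a_1 x_1^d + \cdots + a_N x_N^d, \qquad a_i \in F^{\times},
\end{equation}
over a field $F$. Let $u_d(F)$ be the supremum of the $N$ for which some such form has no nontrivial zero (see \cite{Pumplun}). Thus $u_2(F)$ is the $u$-invariant.

Choi, Dai, Lam and Reznick \cite{CDLR} showed by Weierstrass preparation that $\mathbb{C}((t_1,t_2))$ satisfies the $C_2$ bound for diagonal forms, and left the case of more variables open. Later work has mostly concerned $d=2$. Colliot-Th\'el\`ene, Ojanguren and Parimala \cite{CTOP} treated henselian local domains of dimension $2$, and Y. Hu \cite{Hu} computed the $u$-invariant of Laurent series fields in three variables. In arbitrary dimension, O. Benoist \cite{Benoist} bounded the levels and the Pythagoras numbers. For $n \geq 4$ we know of no published upper bound for $u_d(k((t_1, \ldots, t_n)))$.

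We determine the order of growth of $u_d$ in $d$, for all $n$. Singular rings and function fields are allowed.

\begin{thm}\label{thm:main}
Let $A$ be an excellent henselian local domain whose residue field is algebraically closed of characteristic $0$. Let $F$ be a finitely generated extension of $\Frac A$, and put $n = \dim A + \operatorname{trdeg}(F/\Frac A)$. Then for every $d \geq 2$,
$$
d^n \ \leq \ u_d(F) \ < \ 61\, n!\, d^n .
$$
Moreover, a form \eqref{eqn:form} with $N \geq 61\, n!\, d^n$ represents every element of $F$.
\end{thm}

The lower bound is classical, and the content is the upper bound. Say that $F$ is \emph{$C_i$ for diagonal forms} if $u_d(F) \leq d^i$ for all $d$.

\begin{cor}\label{cor:main}
Let $F$ be $k((t_1, \ldots, t_n))$, with $k$ algebraically closed of characteristic $0$, or the field of meromorphic functions on an irreducible complex analytic germ of dimension $n$. Then:
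\begin{enumerate}
\item $F$ is $C_i$ for diagonal forms, with $i = n + \lceil \log_2 (61\, n!) \rceil$.
\item $\log u_d(F)/\log d$ tends to $n$ as $d \to \infty$.
\end{enumerate}
\end{cor}

These results fall short of the $C_n$ property in two respects. We do not prove the equality $u_d(F) = d^n$, and we obtain no bound polynomial in $d$ for non-diagonal forms.

\subsection{Sketch of the main ideas}

We may assume that $A$ is complete, with maximal ideal $\fm$. Take a regular projective model $Y$ of $F$ over $A$ on which the $a_i$ and $\fm$ define divisors supported on a simple normal crossings divisor $D$. We let the unknowns range over sections of sufficiently ample sheaves, so that \eqref{eqn:form} becomes a polynomial map $\Phi : \Lambda \to T$ of finite $A$-modules. By Newton's method, it is enough to find a zero of $\Phi$ modulo $\fm T$ at which the differential is surjective.

We find one by working through the strata of $D$ in the closed fiber. On a stratum of dimension $w$, a sum of $O(d^w)$ terms that have the same order of vanishing there defines a dominant map (\S \ref{sec:surj}). A sum of two dominant maps in independent variables is surjective, and this solves the equations on that stratum.

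On a stratum of codimension $c$, the pigeonhole principle provides $N/d^c$ coefficients with the same orders modulo $d$. As $w + c \leq n$, this suggests that $O(d^n)$ variables are enough. The difficulty is that the number of strata is unbounded, so each variable has to serve many strata with conflicting requirements. We therefore write each $x_i$ as a sum of auxiliary unknowns, each serving one stratum. In \S \ref{sec:exponent} we choose their orders of vanishing so that the cross terms do no harm. In \S \ref{sec:zeros} we solve the resulting triangular system.

Several ingredients are familiar. Sorting coefficients by their valuations modulo $d$ is standard for additive equations over local fields; see Davenport--Lewis \cite{DL}. Proving dominance through the differential is Terracini's method. On $\mathbb{P}^w$, a sharper version of Lemma \ref{lem:surj} underlies the theorem of Fr\"oberg--Ottaviani--Shapiro \cite{FOS} on sums of powers of forms. The passage from dominance to surjectivity by doubling is used for ranks by Blekherman--Teitler \cite{BT}.

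\bigskip

\textbf{Conventions:} We fix an integer $d \geq 2$ and an algebraically closed field $k$ of characteristic $0$. We put $\N = \{0,1,2,\ldots\}$. Integer vectors are compared coordinatewise; $\mu > \nu$ means $\mu \geq \nu$ and $\mu \neq \nu$, and $|\mu|$ is the sum of the coordinates. For $w \in \N$ we put
\begin{equation}\label{eqn:g}
g_w := (w+1) \binom{(w+1)d-1}{w}.
\end{equation}

\section{Recollection of some known results}\label{sec:recollection}

We state the results from the literature that the proof uses. In \S \ref{sec:recollection}, $A$, $F$ and $n$ are as in Theorem \ref{thm:main}, $\fm$ is the maximal ideal of $A$, and $k = A/\fm$.

\subsection{Approximation}

\begin{thm}[Rotthaus \cite{Rotthaus}, Popescu \cite{Popescu}]\label{thm:approx}
Let a finite system of polynomial equations over $A$ have a solution in the completion $\widehat{A}$. Then for each $m \geq 1$ it has a solution in $A$ congruent to the given one modulo $\fm^m \widehat{A}$.
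\end{thm}

It follows that $\widehat{A}$ is a domain, and that $\Frac A$ is algebraically closed in $\Frac \widehat{A}$.

\subsection{Models}

A \emph{model} of $F$ is a regular integral scheme $Y$, projective over $A$, with function field $F$. It has dimension $n$ by the dimension formula. For a divisor $E$ on $Y$, we regard $\sO(E)$ as the sheaf of those $x \in F$ with $\dv(x) + E \geq 0$.

\begin{lem}\label{lem:model}
Suppose $\dim A \geq 1$, and let $a_1, \ldots, a_N \in F^{\times}$. There are a model $Y$ and a simple normal crossings divisor $D$ on $Y$, with irreducible components $(D_v)_{v \in V}$, such that:
\begin{enumerate}
\item each $\dv(a_i)$ is supported on $D$;
\item $\fm \sO_Y = \sO(-Z)$ for an effective divisor $Z$ supported on $D$;
\item there is a partition $V = V_1 \sqcup \cdots \sqcup V_n$, with empty parts allowed, such that distinct components in the same part are disjoint.
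\end{enumerate}
\end{lem}

\begin{proof}
Resolution of singularities and principalization for excellent schemes of characteristic $0$ (\cite{Hironaka}, \cite{Temkin}) give (1) and (2).

For (3), take the barycentric subdivision. That is, for $c = n, n-1, \ldots, 2$ in turn, blow up the strict transforms of the strata of codimension $c$ of $D$. The reduced preimage of $D$ has simple normal crossings. Its components correspond to the strata of $D$, and two of them meet only if one of the two strata contains the other. Let $V_c$ consist of the components that come from strata of codimension $c$.
\end{proof}

We also use Serre's vanishing theorem \cite[Ch.III, Theorem 5.2]{Hartshorne} in the following form.

\begin{thm}\label{thm:Serre}
Let $X$ be projective over a noetherian ring, and let $\sO(1)$ be very ample. The global sections of a coherent sheaf on $X$ form a finite module. If $\mathcal{F} \to \mathcal{F}'$ is a surjection of coherent sheaves, then $H^0(X, \mathcal{F}(e)) \to H^0(X, \mathcal{F}'(e))$ is surjective for $e \gg 0$.
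\end{thm}

\section{Exponent systems}\label{sec:exponent}

This section is purely combinatorial. In \S \ref{sec:exp def} we define the data that will prescribe the orders of vanishing of the auxiliary unknowns. We construct them in \S \ref{sec:exp exist}, and count the variables used in \S \ref{sec:count}.

\subsection{The definition}\label{sec:exp def}

Let $n \geq 0$, let $V = V_1 \sqcup \cdots \sqcup V_n$ be a finite set, and let $\alpha_1, \ldots, \alpha_N \in \Z^V$. A \emph{face} is a subset $\sigma \subset V$, possibly empty, with at most one element in each $V_{\ell}$. We write $\mu|_{\sigma} \in \Z^{\sigma}$ for the restriction of $\mu \in \Z^V$.

\begin{defn}\label{defn:system}
Consider a nonempty finite set $\Gamma$ in which each $\gamma$ is equipped with
\begin{itemize}
\item an \emph{index} $i(\gamma) \in \{1, \ldots, N\}$,
\item a vector $\mu_{\gamma} \in \N^V$ with $\mu_{\gamma} \equiv \alpha_{i(\gamma)} \pmod d$, and
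\item a face $h(\gamma)$, called its \emph{home}.
\end{itemize}

For a face $\sigma$, a vector $\nu \in \N^{\sigma}$ is \emph{popular} if at least $2 g_{n - |\sigma|}$ elements $\gamma$ satisfy $h(\gamma) = \sigma$ and $\mu_{\gamma}|_{\sigma} = \nu$.

A \emph{mixed tuple} is a tuple $(\gamma_1, \ldots, \gamma_d)$ of elements that have the same index and are not all equal. Its \emph{mean} is $(\mu_{\gamma_1} + \cdots + \mu_{\gamma_d})/d$, which lies in $\N^V$.

We call $\Gamma$ an \emph{exponent system} if the following hold.
\begin{enumerate}
\item[(E1)] Let $\mu$ be one of the $\mu_{\gamma}$, or the mean of a mixed tuple. For every face $\sigma$ there is a popular $\nu \in \N^{\sigma}$ with $\mu|_{\sigma} \geq \nu$.
\item[(E2)] Let $\mu$ be the mean of a mixed tuple containing $\gamma$, and let $\sigma = h(\gamma)$. Then there is a popular $\nu \in \N^{\sigma}$ with $\mu|_{\sigma} > \nu$. \qed
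\end{enumerate}
\end{defn}

\begin{remk}
In \S \ref{sec:zeros}, we substitute $x_i = \sum_{i(\gamma) = i} y_{\gamma}$. The vector $\mu_{\gamma}$ prescribes the vanishing of $a_i y_{\gamma}^d$, and the means prescribe that of the cross terms. Condition (E1) ensures that enough unknowns attain each minimal order of vanishing. Condition (E2) makes the cross terms that contain $y_{\gamma}$ negligible where $y_{\gamma}$ is used.
\qed
\end{remk}

\subsection{The existence}\label{sec:exp exist}

Define integers $N_n$ by
\begin{equation}\label{eqn:N}
N_0 = 2 g_0, \qquad N_n = n d N_{n-1} + 2 g_n .
\end{equation}
They do not depend on the size of $V$.

\begin{prop}\label{prop:system}
If $N \geq N_n$, then an exponent system exists.
\end{prop}

\begin{proof}
We argue by induction on $n$. For $n = 0$, take $2g_0$ elements with distinct indices and home $\emptyset$. There is no mixed tuple.

Let $n \geq 1$. For $u \in V$, let $\ell(u)$ be the number with $u \in V_{\ell(u)}$. For $j \in \Z$, let $\langle j \rangle \in \{1, \ldots, n\}$ be congruent to $j$ modulo $n$. Choose disjoint subsets $I_0, I_1, \ldots, I_n$ of $\{1, \ldots, N\}$ with $|I_0| = 2g_n$ and $|I_{\ell}| = d N_{n-1}$ for $\ell \geq 1$.

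Let $v \in V_{\ell}$. There is an integer $0 \leq r_v < d$ such that $\alpha_i(v) \equiv r_v \pmod d$ for at least $N_{n-1}$ indices $i \in I_{\ell}$. Restrict these $\alpha_i$ to $V \setminus V_{\ell}$, which has $n-1$ parts. The induction hypothesis gives an exponent system $\Gamma_v$ for them. Denote its vectors by $\mu'_{\gamma}$ and its homes by $h'(\gamma)$. Choose a positive multiple $b$ of $d$ that exceeds all coordinates of all the $\mu'_{\gamma}$, for all $v \in V$.

Let $\Gamma$ be the disjoint union of $I_0$ and the sets $\Gamma_v$, $v \in V$. An element $i \in I_0$ gets the index $i$, the home $\emptyset$, and any vector congruent to $\alpha_i$ with all coordinates $\geq nb$. An element $\gamma \in \Gamma_v$, with $v \in V_{\ell}$, keeps its index. It gets the home $\{v\} \cup h'(\gamma)$ and a vector such that
\begin{equation}\label{eqn:mu}
\begin{cases}
\mu_{\gamma}(v) = r_v, & \\
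\mu_{\gamma}(u) = \mu'_{\gamma}(u) + b \langle \ell(u) - \ell \rangle & \text{for } u \notin V_{\ell}, \\
\mu_{\gamma}(u) \geq dnb, \quad \mu_{\gamma}(u) \equiv \alpha_{i(\gamma)}(u) \pmod d & \text{for } u \in V_{\ell} \setminus \{v\}.
\end{cases}
\end{equation}

Let $\sigma$ be a face containing $v$, and let $\nu' \in \N^{\sigma \setminus \{v\}}$ be popular for $\Gamma_v$. Since $(n-1) - |\sigma \setminus \{v\}| = n - |\sigma|$, the vector $\nu \in \N^{\sigma}$ given by
\begin{equation}\label{eqn:nu}
\nu(v) = r_v, \qquad \nu(u) = \nu'(u) + b \langle \ell(u) - \ell(v) \rangle \quad (u \neq v)
\end{equation}
is popular for $\Gamma$.

Call $\mu \in \N^V$ \emph{$\ell$-large on $\sigma$} if $\mu(u) \geq b \langle \ell(u) - \ell \rangle$ for all $u \in \sigma$.

\medskip

\textbf{Claim:} \emph{If $\mu$ is $\ell$-large on a nonempty face $\sigma$, then $\mu|_{\sigma} > \nu$ for some popular $\nu \in \N^{\sigma}$.}

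\medskip

Choose $v \in \sigma$ for which $j = \langle \ell(v) - \ell \rangle$ is smallest. For $u \in \sigma \setminus \{v\}$ we then have
$$
\langle \ell(u) - \ell(v) \rangle = \langle \ell(u) - \ell \rangle - j \leq \langle \ell(u) - \ell \rangle - 1 .
$$
By (E1) for $\Gamma_v$, there is a popular $\nu' \in \N^{\sigma \setminus \{v\}}$. Its coordinates are less than $b$. The vector $\nu$ of \eqref{eqn:nu} thus satisfies $\nu(v) < b \leq \mu(v)$, and $\nu(u) < b \langle \ell(u) - \ell \rangle \leq \mu(u)$ for $u \neq v$. This proves the Claim.

\medskip

We now check (E1) and (E2). The elements of $I_0$ make the empty vector popular, so (E1) holds for $\sigma = \emptyset$. They belong to no mixed tuple, and their vectors are $1$-large on every face, so the Claim gives (E1) for them. Two cases remain.

Suppose that $\mu$ is the vector of an element of $\Gamma_v$, or the mean of a mixed tuple contained in $\Gamma_v$. On a nonempty face that does not contain $v$, the vector $\mu$ is $\ell(v)$-large by \eqref{eqn:mu}, and the Claim gives (E1). On a face that contains $v$, the condition (E1) follows from (E1) for $\Gamma_v$ and \eqref{eqn:nu}. The homes of the elements of $\Gamma_v$ contain $v$, so (E2) follows in the same way from (E2) for $\Gamma_v$.

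Suppose that $\mu$ is the mean of a mixed tuple that meets at least two of the $\Gamma_v$. The common index lies in a single $I_{\ell}$, so all these $v$ lie in $V_{\ell}$. For each $u \in V_{\ell}$, some member of the tuple lies outside $\Gamma_u$, and hence $\mu(u) \geq dnb/d = nb$. For $u \notin V_{\ell}$ we have $\mu(u) \geq b \langle \ell(u) - \ell \rangle$. So $\mu$ is $\ell$-large on every face. The homes of the members are nonempty, and the Claim gives both (E1) and (E2).
\end{proof}

\subsection{The number of variables}\label{sec:count}

\begin{lem}\label{lem:count}
We have $N_n < 61\, n!\, d^n$.
\end{lem}

\begin{proof}
By \eqref{eqn:g}, $g_w \leq (w+1)^{w+1} d^w / w!$. Hence \eqref{eqn:N} gives
$$
\frac{N_n}{n!\, d^n} = \sum_{w=0}^n \frac{2 g_w}{w!\, d^w} \leq \sum_{w=0}^{\infty} \theta_w, \qquad \theta_w := \frac{2 (w+1)^{w+1}}{(w!)^2}.
$$
One computes $\theta_0 + \cdots + \theta_6 < 58.3$ and $\theta_7 < 1.33$. For $w \geq 7$,
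$$
\frac{\theta_{w+1}}{\theta_w} = \frac{1}{w+1} \Bigl(1 + \frac{1}{w+1}\Bigr)^{w+2} \leq \frac{4}{w+1} \leq \frac{1}{2}.
$$
So the sum is less than $58.3 + 2.66 < 61$.
\end{proof}

\section{Sums of powers of sections}\label{sec:surj}

In \S \ref{sec:surj}, we prove the two facts that solve the equations on a single stratum.

\subsection{A surjectivity lemma}

\begin{lem}\label{lem:surj}
Let $W$ be a projective $k$-scheme of dimension $\leq w$, with a very ample $\sO(1)$. Let $\sG$ and $(\sM_{\gamma})_{\gamma \in G}$ be invertible sheaves on $W$, where $|G| = g_w$. For $e \gg 0$, the tuples $(y_{\gamma}) \in \bigoplus_{\gamma} H^0(W, \sM_{\gamma}(e))$ for which the map
\begin{equation}\label{eqn:mult}
\bigoplus_{\gamma \in G} H^0\bigl(W, \sG \otimes \sM_{\gamma}^{1-d}(e)\bigr) \to H^0\bigl(W, \sG(de)\bigr), \qquad (z_{\gamma}) \mapsto \sum_{\gamma} y_{\gamma}^{d-1} z_{\gamma},
\end{equation}
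is surjective form a nonempty Zariski open set.
\end{lem}

\begin{proof}
The condition is open, so we need only one such tuple. Choose $s_0, \ldots, s_w \in H^0(W, \sO(1))$ without a common zero. They define a finite morphism $W \to \mathbb{P}^w$. Hence there is $c_0 \geq 0$ such that, for all $j \geq c_0$, the space $H^0(\sG(j))$ is the sum of the subspaces $s^{\beta} H^0(\sG(c_0))$ over the monomials $s^{\beta}$ of degree $j - c_0$.

Put $q = (w+1)(d-1)$. There are $\binom{q+w}{w} = g_w/(w+1)$ vectors $\lambda \in \N^{w+1}$ with $|\lambda| = q$. Partition $G$ into blocks $G_{\lambda}$ of size $w+1$, indexed by these vectors.

Choose $c_1 \geq 0$ such that all $\sM_{\gamma}(c)$ with $c \geq c_1$ are globally generated. Write $e = c + qf$ with $c_1 \leq c < c_1 + q$. Only finitely many $c$ occur, so we may fix $c$ and let $f$ grow. As $\dim W \leq w$, we can choose $\tau_{\gamma} \in H^0(\sM_{\gamma}(c))$ such that the $w+1$ sections in each block have no common zero. Put
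$$
y_{\gamma} = \tau_{\gamma}\, s^{f \lambda} \qquad \text{for } \gamma \in G_{\lambda}.
$$

For each $\lambda$, the sections $\tau_{\gamma}^{d-1}$ define a surjection
$$
\bigoplus_{\gamma \in G_{\lambda}} \sG \otimes \sM_{\gamma}^{1-d} \to \sG((d-1)c)
$$
that does not depend on $f$. We have $e + (d-1)c = de - (d-1)qf$. By Theorem \ref{thm:Serre}, for $f \gg 0$ the image of \eqref{eqn:mult} therefore contains
$$
s^{(d-1) f \lambda} H^0\bigl(\sG(de - (d-1)qf)\bigr)
$$
for every $\lambda$.

It remains to see that each monomial $s^{\beta}$ of degree $de - c_0$ is divisible by some $s^{(d-1) f \lambda}$. For $f > c_0$ we have
$$
\sum_{j=0}^w \Bigl\lfloor \frac{\beta_j}{(d-1)f} \Bigr\rfloor > \frac{dqf - c_0}{(d-1)f} - (w+1) = q - \frac{c_0}{(d-1)f} > q - 1 .
$$
So the left side is at least $q$, and a suitable $\lambda$ exists.
\end{proof}

\subsection{Adding two dominant maps}

\begin{lem}\label{lem:two}
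Let $E, E', Q$ be finite-dimensional $k$-vector spaces. Let $\phi : E \to Q$ and $\phi' : E' \to Q$ be polynomial maps whose differentials at $0$ are surjective. Then $\phi(U) + \phi'(U') = Q$ for all nonempty Zariski open sets $U \subset E$ and $U' \subset E'$.
\end{lem}

\begin{proof}
Both maps are dominant. By Chevalley's theorem, for each $q \in Q$ the sets $\phi(U)$ and $q - \phi'(U')$ contain dense open subsets of $Q$. Hence they meet.
\end{proof}

\section{The construction of zeros}\label{sec:zeros}

In \S \ref{sec:zeros}, we suppose that $A$ is complete and that $\dim A \geq 1$. We fix a coefficient field $k \subset A$ and a form \eqref{eqn:form} with $N \geq N_n$. We define the map $\Phi$ in \S \ref{sec:Phi} and filter its target in \S \ref{sec:filtration}. We solve the equation modulo $\fm$ in \S \ref{sec:mod m}, and lift the solution in \S \ref{sec:lift}.

\subsection{The auxiliary unknowns}\label{sec:Phi}

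Take $Y$, $D$, $Z$ and $V = V_1 \sqcup \cdots \sqcup V_n$ as in Lemma \ref{lem:model}. We identify $\mu \in \Z^V$ with the divisor $\sum_v \mu(v) D_v$. Proposition \ref{prop:system} gives an exponent system $\Gamma$ for the vectors $\alpha_i = \dv(a_i)$.

For $\sigma \subset V$, put
$$
D_{\sigma} = \bigcap_{v \in \sigma} D_v, \qquad U_{\sigma} = Y \setminus \bigcup_{v \notin \sigma} D_v .
$$
Let $\Sigma$ be the set of those $\sigma$ with $D_{\sigma} \neq \emptyset$. It consists of faces and is closed under taking subsets. The open sets $U_{\sigma}$, $\sigma \in \Sigma$, cover $Y$.

An \emph{upper set} is a nonempty subset $P \subset \N^V$ with $P + \N^V = P$. It defines the coherent ideal $\mathcal{I}(P) = \sum_{\mu \in P} \sO(-\mu)$. The restriction of $\mathcal{I}(P)$ to $U_{\sigma}$ depends only on the projection $P|_{\sigma} \subset \N^{\sigma}$.

Let $S$ be the upper set generated by the $\mu_{\gamma}$, and put $\sT = \mathcal{I}(S)$. Every popular vector in $\N^{\sigma}$ lies in $S|_{\sigma}$. So (E1) shows that
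\begin{equation}\label{eqn:mixed in T}
\sO(-\mu) \subset \sT \quad \text{for the mean $\mu$ of every mixed tuple.}
\end{equation}

Fix a divisor $H$ on $Y$ that is very ample over $A$, and write $\sT(j)$ for $\sT \otimes \sO(jH)$. Put $M_{\gamma} = (\alpha_{i(\gamma)} - \mu_{\gamma})/d \in \Z^V$. For an integer $e$, to be chosen in \S \ref{sec:mod m}, consider the finite $A$-modules
$$
\Lambda = \bigoplus_{\gamma \in \Gamma} H^0\bigl(Y, \sO(M_{\gamma} + eH)\bigr), \qquad T = H^0\bigl(Y, \sT(de)\bigr) \subset F .
$$
For $y = (y_{\gamma}) \in \Lambda$, define
\begin{equation}\label{eqn:Phi}
x_i(y) = \sum_{i(\gamma) = i} y_{\gamma} \in F, \qquad \Phi(y) = \sum_{i=1}^N a_i\, x_i(y)^d .
\end{equation}
A term $a_i y_{\gamma_1} \cdots y_{\gamma_d}$ in the expansion of $\Phi(y)$ is a section of $\sO(-\mu + deH)$, where $\mu = (\mu_{\gamma_1} + \cdots + \mu_{\gamma_d})/d$. By \eqref{eqn:mixed in T} it lies in $T$. Thus $\Phi$ is the restriction to the diagonal of an $A$-multilinear map $\Lambda^d \to T$. We write $\Phi'_y : \Lambda \to T$ for its differential at $y$.

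For each $\sigma \in \Sigma$ and each popular $\nu \in \N^{\sigma}$, fix two disjoint sets $G_{\sigma,\nu}$ and $G'_{\sigma,\nu}$. Each consists of $g_{n-|\sigma|}$ elements $\gamma$ with $h(\gamma) = \sigma$ and $\mu_{\gamma}|_{\sigma} = \nu$. Sets attached to different pairs $(\sigma,\nu)$ are automatically disjoint.

\subsection{A triangular filtration}\label{sec:filtration}

\begin{lem}\label{lem:filtration}
There are ideals $\fm \sT = \sT_0 \subset \sT_1 \subset \cdots \subset \sT_r = \sT$ with the following property. For each $1 \leq j \leq r$ there are $\sigma \in \Sigma$, a popular $\nu \in \N^{\sigma}$, and $B \in \N^V$ such that:
\begin{enumerate}
\item $D_{\sigma}$ is a projective $k$-scheme of dimension $\leq n - |\sigma|$;
\item $\sT_j = \sT_{j-1} + \sO(-B)$, and $\sO(-B-D_v) \subset \sT_{j-1}$ for $v \in \sigma$;
\item $C_{\gamma} := B - \mu_{\gamma} \geq 0$ for all $\gamma \in G_{\sigma,\nu} \cup G'_{\sigma,\nu}$;
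\item $\sO(-\mu - C_{\gamma}) \subset \sT_{j-1}$ whenever $\gamma \in G_{\sigma,\nu} \cup G'_{\sigma,\nu}$ and $\mu$ is the mean of a mixed tuple containing $\gamma$.
\end{enumerate}
\end{lem}

\begin{proof}
We construct upper sets $S_0 \subsetneq S_1 \subsetneq \cdots$ inside $S$, and put $\sT_j = \mathcal{I}(S_j)$. Start with $S_0 = S + Z$, so that $\sT_0 = \fm \sT$.

Suppose that $S_{j-1}$ is given. If $S_{j-1}|_{\sigma} = S|_{\sigma}$ for all $\sigma \in \Sigma$, then $\sT_{j-1} = \sT$ and we stop. Otherwise choose $\sigma \in \Sigma$ minimal such that
$$
R := S|_{\sigma} \setminus S_{j-1}|_{\sigma} \neq \emptyset .
$$
Then $Z|_{\sigma} \neq 0$. So the regular scheme $D_{\sigma}$, which has codimension $|\sigma|$, lies in the closed fiber. This gives (1).

The set $R$ is finite. Indeed, let $\rho$ be one of the finitely many minimal elements of $S|_{\sigma}$, and let $v \in \sigma$. By the minimality of $\sigma$, the restriction of $\rho$ to $\sigma \setminus \{v\}$ lies in the projection of $S_{j-1}$. So $\rho + t D_v \in S_{j-1}|_{\sigma}$ for large $t$. As this holds for each $v \in \sigma$, only finitely many elements of $R$ are $\geq \rho$.

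By (E1), each element of $R$ is $\geq$ some popular vector. Choose $\beta \in R$ and a popular $\nu \leq \beta$ with $|\beta - \nu|$ as large as possible. This choice has the following consequence:
\begin{equation}\label{eqn:maximal}
\text{if $\nu' \in \N^{\sigma}$ is popular and $\rho > \nu'$, then $\rho + \beta - \nu \in S_{j-1}|_{\sigma}$.}
\end{equation}
For the vector $\beta' = \rho + \beta - \nu$ is $\geq \nu'$, so it lies in $S|_{\sigma}$. It is not in $R$, because $|\beta' - \nu'| > |\beta - \nu|$.

Let $B$ be equal to $\beta$ on $\sigma$, and to a large integer on $V \setminus \sigma$. Then (3) holds, with $C_{\gamma}|_{\sigma} = \beta - \nu$. In particular $B \in S$. Put $S_j = S_{j-1} \cup (B + \N^V)$.

Apply \eqref{eqn:maximal} to $\rho = \nu + D_v$ for $v \in \sigma$. Using (E2), apply it also to $\rho = \mu|_{\sigma}$ for $\mu$ as in (4). We find that the restrictions to $\sigma$ of $B + D_v$ and of $\mu + C_{\gamma}$ lie in $S_{j-1}|_{\sigma}$. There are finitely many of these vectors. If the coordinates of $B$ outside $\sigma$ are large enough, they therefore all lie in $S_{j-1}$. This gives (2) and (4).

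Finally $S_j \neq S_{j-1}$, since $\beta \in R$. The process stops, because upper sets of $\N^V$ satisfy the ascending chain condition.
\end{proof}

\subsection{Solving modulo $\fm$}\label{sec:mod m}

The filtration does not depend on $e$. Put $T_j = H^0(Y, \sT_j(de))$.

\begin{prop}\label{prop:mod m}
For $e \gg 0$ we have $T_0 = \fm T$, and there is $y \in \Lambda$ such that $\Phi(y) \in \fm T$ and $\Phi'_y : \Lambda \to T$ is surjective.
\end{prop}

\begin{proof}
Let $1 \leq j \leq r$, with the data $\sigma, \nu, B, C_{\gamma}$ of Lemma \ref{lem:filtration}. We call $G_{\sigma,\nu}$ and $G'_{\sigma,\nu}$ the two \emph{groups of the step $j$}. A group may belong to several steps, and distinct groups are disjoint.

By Lemma \ref{lem:filtration}-(2), the sheaf $\sT_j/\sT_{j-1}$ is a quotient of $\sO(-B)|_{D_{\sigma}}$. Also, generators of $\fm$ define a surjection from a finite sum of copies of $\sT$ onto $\sT_0$. By Theorem \ref{thm:Serre}, the following hold for $e \gg 0$:
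\begin{enumerate}
\item[(a)] $T_0 = \fm T$.
\item[(b)] For each step, $T_j/T_{j-1} = H^0(Y, (\sT_j/\sT_{j-1})(de))$, and this space is a quotient of $H^0(D_{\sigma}, \sO(-B + deH))$.
\item[(c)] For each step and each $\gamma$ in its groups, all sections of $\sO(M_{\gamma} + eH)|_{D_{\sigma}}$ and of $\sO(M_{\gamma} - C_{\gamma} + eH)|_{D_{\sigma}}$ extend to $Y$.
\end{enumerate}

Let $G$ be a group of some step, with home $\sigma$. Apply Lemma \ref{lem:surj} with
$$
W = D_{\sigma}, \quad w = n - |\sigma|, \quad \sM_{\gamma} = \sO(M_{\gamma})|_W, \quad \sG = \sO(-B)|_W,
$$
once for each step to which $G$ belongs. For $e \gg 0$, the intersection of the resulting open sets is a nonempty open set $\Omega_G$. Call $y \in \Lambda$ \emph{good} if $(y_{\gamma}|_{D_{\sigma}})_{\gamma \in G} \in \Omega_G$ for every such group $G$. Good elements exist by (c), since the groups are disjoint.

\medskip

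\textbf{Claim:} \emph{Let $y$ be good, and let $1 \leq j \leq r$.
\begin{enumerate}
\item[(i)] We have $T_j \subset \Phi'_y(\Lambda) + T_{j-1}$.
\item[(ii)] If $\Phi(y) \in T_j$, then there is a good $\tilde{y}$ with $\Phi(\tilde{y}) \in T_{j-1}$.
\end{enumerate}}

\medskip

Let $G$ and $G'$ be the groups of the step $j$. For $\gamma \in G \cup G'$, use (c) to choose a finite-dimensional $k$-subspace
$$
E_{\gamma} \subset H^0\bigl(Y, \sO(M_{\gamma} - C_{\gamma} + eH)\bigr)
$$
that maps onto the sections of this sheaf over $D_{\sigma}$. As $C_{\gamma} \geq 0$, the spaces $E = \bigoplus_{\gamma \in G} E_{\gamma}$ and $E' = \bigoplus_{\gamma \in G'} E_{\gamma}$ lie in $\Lambda$.

Let $\delta \in E \oplus E'$, and expand $\Phi(y + \delta) - \Phi(y)$. Every term contains a factor $\delta_{\gamma}$ with $\gamma \in G \cup G'$. A term that comes from a mixed tuple with mean $\mu$ is then a section of $\sO(-\mu - C_{\gamma} + deH)$, so it lies in $T_{j-1}$ by Lemma \ref{lem:filtration}-(4). The other terms are sections of $\sO(-\mu_{\gamma} - C_{\gamma} + deH) = \sO(-B + deH)$, so they lie in $T_j$. Hence
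\begin{align}
\Phi(y + \delta) - \Phi(y) &\equiv \sum_{\gamma \in G \cup G'} a_{i(\gamma)} \bigl( (y_{\gamma} + \delta_{\gamma})^d - y_{\gamma}^d \bigr) \pmod{T_{j-1}}, \label{eqn:difference} \\
\Phi'_y(\delta) &\equiv d \sum_{\gamma \in G \cup G'} y_{\gamma}^{d-1} \cdot a_{i(\gamma)} \delta_{\gamma} \pmod{T_{j-1}}. \label{eqn:differential}
\end{align}
The sums over $G$ and over $G'$ in \eqref{eqn:difference} define polynomial maps
$$
\phi : E \to T_j/T_{j-1}, \qquad \phi' : E' \to T_j/T_{j-1}.
$$
Their differentials at $0$ are the corresponding parts of \eqref{eqn:differential}.

Since $\dv(a_{i(\gamma)}) = d M_{\gamma} + \mu_{\gamma}$, multiplication by $a_{i(\gamma)}$ is an isomorphism
$$
\sO(M_{\gamma} - C_{\gamma} + eH) \overset{\simeq}{\longrightarrow} \sO\bigl(-B + (1-d) M_{\gamma} + eH\bigr).
$$
Up to the factor $d$, the differential of $\phi$ at $0$ is therefore a composite of three maps. The first is $\delta \mapsto (a_{i(\gamma)} \delta_{\gamma}|_{D_{\sigma}})_{\gamma \in G}$, the second is \eqref{eqn:mult}, and the third is the quotient map in (b). The first is surjective by the choice of the $E_{\gamma}$, and the second because $y$ is good. So the differential is surjective, and the same holds for $\phi'$. With \eqref{eqn:differential}, this proves (i).

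The elements $\delta \in E$ for which $y + \delta$ is good form an open set $U$ that contains $0$. Define $U' \subset E'$ in the same way. Goodness is a separate condition on each group, so $y + \delta + \delta'$ is good for all $\delta \in U$ and $\delta' \in U'$. If $\Phi(y) \in T_j$, then Lemma \ref{lem:two} gives such $\delta, \delta'$ with $\phi(\delta) + \phi'(\delta') = -\Phi(y)$ in $T_j/T_{j-1}$. By \eqref{eqn:difference}, the element $\tilde{y} = y + \delta + \delta'$ proves (ii).

\medskip

Start with any good element, and apply (ii) for $j = r, r-1, \ldots, 1$. We get a good $y$ with $\Phi(y) \in T_0 = \fm T$. Applying (i) to this $y$ for all $j$ gives $T = \Phi'_y(\Lambda) + \fm T$. By Nakayama's lemma, $\Phi'_y$ is surjective.
\end{proof}

\subsection{Lifting the solution}\label{sec:lift}

\begin{thm}\label{thm:complete}
Suppose that $A$ is complete, $\dim A \geq 1$ and $N \geq N_n$. For every $c \in F$, the equation $\sum_{i=1}^N a_i x_i^d = c$ has a solution $x \in F^N \setminus \{0\}$.
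\end{thm}

\begin{proof}
As $\sT_0 \neq 0$, there is a divisor $M$ with $c \cdot \sO(dM) \subset \sT_0$. Take $e$ so large that Proposition \ref{prop:mod m} applies, that $T \neq 0$, and that $\sO(M + eH)$ has a nonzero section $z$. Then $t := c z^d$ lies in $T_0 = \fm T$.

Let $y^{(1)}$ be the element given by Proposition \ref{prop:mod m}. Suppose that $y^{(m)} \equiv y^{(1)}$ modulo $\fm \Lambda$, and that $\Phi(y^{(m)}) - t \in \fm^m T$. The map $\Phi'_{y^{(m)}}$ agrees with $\Phi'_{y^{(1)}}$ modulo $\fm T$, so it is surjective. Choose $\delta \in \fm^m \Lambda$ with $\Phi'_{y^{(m)}}(\delta) = t - \Phi(y^{(m)})$, and put $y^{(m+1)} = y^{(m)} + \delta$. By multilinearity,
$$
\Phi(y^{(m+1)}) - t \in \fm^{2m} T \subset \fm^{m+1} T .
$$

The finite $A$-modules $\Lambda$ and $T$ are complete and separated. So the sequence converges to some $y \in \Lambda$ with $\Phi(y) = t$ and $\Phi'_y$ surjective. If all the $x_i(y)$ were zero, then $\Phi'_y$ would vanish by \eqref{eqn:Phi}, since $d \geq 2$. This is impossible, as $T \neq 0$. Hence $x_i = x_i(y)/z$ is a solution of the required kind.
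\end{proof}

\section{The bounds for diagonal forms}\label{sec:bounds}

We now pass from complete to henselian rings, and deduce the results of the introduction.

\subsection{The henselian case}

\begin{proof}[Proof of Theorem \ref{thm:main}]
A model of $F$ has a point whose local ring is regular of dimension $n$. A regular system of parameters $z_1, \ldots, z_n$ there defines a valuation $F^{\times} \to \Z^n$, for the lexicographic order, that sends the $z_j$ to the standard basis. The nonzero terms of
$$
\sum_{\epsilon \in \{0, \ldots, d-1\}^n} z_1^{\epsilon_1} \cdots z_n^{\epsilon_n}\, x_{\epsilon}^d
$$
have distinct values. So this form has no nontrivial zero, and $u_d(F) \geq d^n$.

By Lemma \ref{lem:count}, it remains to prove that for $N \geq N_n$ and $c \in F$, the equation $\sum a_i x_i^d = c$ has a solution $x \neq 0$.

Suppose first that $\dim A \geq 1$. Put $K = \Frac A$ and $\widehat{K} = \Frac \widehat{A}$. Since $K$ has characteristic $0$ and is algebraically closed in $\widehat{K}$, the ring $F \otimes_K \widehat{K}$ is a domain. Theorem \ref{thm:complete} applies to its fraction field, with the same $n$. Clearing denominators, we get $x_0, x_1, \ldots, x_N \in F \otimes_K \widehat{K}$ with
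\begin{equation}\label{eqn:homog}
\sum_{i=1}^N a_i x_i^d = c\, x_0^d, \qquad x_0 \neq 0, \qquad (x_1, \ldots, x_N) \neq 0 .
\end{equation}
Write $x_i = \sum_j f_j \otimes \xi_{ij}$, where the $f_j \in F$ are linearly independent over $K$. After scaling, $\xi_{ij} \in \widehat{A}$. In a $K$-basis of $F$, the equation in \eqref{eqn:homog} becomes a finite polynomial system in the $\xi_{ij}$, whose coefficients we may take in $A$. By Theorem \ref{thm:approx}, it has a solution in $A$ in which the nonzero $\xi_{ij}$ remain nonzero. This gives a solution of \eqref{eqn:homog} in $F$, and we divide by $x_0$.

Suppose now that $\dim A = 0$, so that $F = k(Y)$ for a smooth projective variety $Y$ of dimension $n$. Then $F$ is $C_n$ by \cite{Lang}, which settles the case $c = 0$. For general $c$ we run the argument of \S \ref{sec:zeros} with $\fm = 0$ and one more step. Choose $Y$ and $D$ with the properties (1) and (3) of Lemma \ref{lem:model}. In Lemma \ref{lem:filtration}, start from $\sT_0 = 0$ and $\sT_1 = \sO(-B)$, with $\sigma = \emptyset$ and $B$ larger than all the $\mu_{\gamma}$. Condition (4) is empty for this step, because by (E2) an element with home $\emptyset$ lies in no mixed tuple. Then continue as before from $S_1 = B + \N^V$; condition (1) is now automatic. The proof of the Claim in Proposition \ref{prop:mod m} applies to $\Phi - t$ for any $t \in T$, so $\Phi : \Lambda \to T$ is surjective for $e \gg 0$. For large $e$ there is $z \in F^{\times}$ with $c z^d \in T$, and hence $c$ is represented.
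\end{proof}

\subsection{Laurent series and meromorphic germs}

\begin{proof}[Proof of Corollary \ref{cor:main}]
The ring $k[[t_1, \ldots, t_n]]$ and the local ring of an irreducible complex analytic germ are excellent henselian local domains. So Theorem \ref{thm:main} applies, and (2) follows by taking logarithms. For (1), we have $u_1(F) = 1$, and $61\, n! \leq 2^{i-n} \leq d^{i-n}$ for $d \geq 2$.
\end{proof}

\begin{remk}
The exact $C_n$ bound for diagonal forms would require more than an improvement of the constants above. Lemma \ref{lem:two} uses two groups of variables, each dominant by itself. On $\mathbb{P}^n$, a dimension count shows that a single such group already needs $d^n$ members when $e$ is large.
\qed
\end{remk}

\end{document}
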